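\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,enumerate,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
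\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ent}{\mathbf{H}}
\newcommand{\defn}[1]{{\bf #1}}

\begin{document}

\title[Elekes-Szabó for the Cremona group]{Elekes-Szabó for the Cremona group, and approximate subgroups of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $K$-approximate group of birational transformations of the complex plane is covered by $K^{O(1)}$ cosets of a finite-by-nilpotent group. The exponent is absolute, and nothing is assumed about the degrees of the transformations. A power-saving bound of Elekes-Szabó type for composition follows.
\end{abstract}

\maketitle

\section{Introduction}

Bays, Dobrowolski and Zou \cite{BDZ} proved that a connected complex algebraic group is nilpotent exactly when it contains finite sets in \emph{weak general position} with almost quadratically many solutions to $ab=c$. Weak general position asks that each proper subvariety of bounded complexity contain only a polynomially small proportion of the set. Behind their result lies the theorem of Breuillard, Green and Tao \cite{BGT-lin} that a $K$-approximate subgroup of $\GL_d(\C)$ is covered by $K^{O_d(1)}$ cosets of a nilpotent group; see also \cite{Helfgott,PS}. This is a polynomial form of the Helfgott-Lindenstrauss conjecture. In an arbitrary group, some number of cosets of a finite-by-nilpotent group suffices, and this number depends only on $K$ \cite{BGT}. That proof gives no bound, and an example of Eberhard \cite{Eberhard} shows that no polynomial bound holds in general.

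Here we solve the polynomial problem for the Cremona group $\Cr$ of birational transformations of $\PP^2(\C)$. This group is a countable union of varieties, but it is neither algebraic nor linear. Elekes-Szabó problems for some of its subgroups are treated in \cite{cubic} and \cite{BZ}, and \cite{cubic} expresses the expectation that nilpotent groups govern such problems in general. Those papers study the action of a fixed algebraic family of maps on a surface, so degrees are bounded. For approximate subgroups of $\Cr$ of arbitrary degree, we know of no earlier bound beyond that of \cite{BGT}.

\begin{definition}
Let $K\geq2$. A finite subset $A$ of a group is a \defn{$K$-approximate subgroup} if $1\in A=A^{-1}$ and $AA$ is covered by $K$ left translates of $A$. A group is \defn{finite-by-nilpotent} if its quotient by some finite normal subgroup is nilpotent.
\end{definition}

\begin{theorem}\label{t:main}
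There is an absolute constant $C$ such that every $K$-approximate subgroup of $\Cr$ is covered by at most $K^C$ left cosets of a finite-by-nilpotent subgroup of $\Cr$.
\end{theorem}

\begin{corollary}\label{c:ES}
There is an absolute constant $c>0$ with the following property. Let $A_1,A_2,A_3\subseteq\Cr$ have at most $N$ elements each, and let $\eta>0$. Suppose that every coset of a finite-by-nilpotent subgroup contains at most $N^{1-\eta}$ elements of $A_1$. Then
\[|\{(f,g)\in A_1\times A_2: f\circ g\in A_3\}|=O(N^{2-c\eta}).\]
\end{corollary}

The theorem applies to the polynomial automorphisms of $\C^2$, and to the automorphism groups of all rational surfaces at once, whatever their Picard rank. In contrast with the linear case, the finite normal subgroup cannot be dispensed with, and the nilpotency class cannot be bounded (Remark~\ref{r:sharp}).

The proof is built around the method of \cite{BDZ}. In Section~\ref{s:wgp} we take a smallest variety containing a dense part of a given approximate group of bounded degree. That part is in weak general position, which forces the variety to be a coset of an algebraic group, and \cite{BGT-lin} then makes this group nilpotent. Two further things are needed.

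First, $\Cr$ has solvable subgroups of infinite dimension. We handle them in Sections~\ref{s:metab} and \ref{s:special} by sum-product arguments, in the manner of \cite{BG} and \cite[Proposition~2.6]{BDZ}. Here there may be unboundedly many characters in play, and we cannot afford to lose a power of $K$ for each. We avoid this loss by putting the set in general position with respect to all the characters simultaneously, using the entropy methods of \cite{GMT,GGMT}.

Second, we must produce a set of bounded degree to begin with. In Section~\ref{s:degree} we let $\Cr$ act on an infinite-dimensional hyperbolic space, following Cantat \cite{Cantat}. We show that a dense part of any approximate group acts almost by translations along a geodesic segment, so that its commutators almost fix a point. Product sets in hyperbolic spaces are studied in \cite{DS} under an acylindricity hypothesis, which fails here. Its place is taken by an inequality of Noether-Fano type, which describes the maps almost fixing a point. A related analysis, near the axis of a loxodromic map, appears in \cite{CGL}.

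\subsection{Setup}
Throughout, $A$ is a $K$-approximate subgroup, and implied constants are absolute unless indicated. By \defn{few} we mean at most $K^{O(1)}$. A subset of $A^{O(1)}$ is \defn{large} if it has at least $K^{-O(1)}|A|$ elements. Cosets and translates are on the left unless we say otherwise. A set is \defn{concentrated} on a subgroup $H$ if it is covered by few cosets of $H$. A set concentrated on $H$ and on $H'$ is concentrated on $H\cap H'$. The \emph{commutators of $A$} are the elements $[a,b]=a^{-1}b^{-1}ab$ with $a,b\in A$.

\begin{fact}[see \cite{Tao,Tointon}]\label{f:basic}\mbox{}
\begin{enumerate}[(i)]
\item If $H$ is a subgroup and $k\geq2$, then $A^k\cap H$ is covered by $K^{k-1}$ translates of $A^2\cap H$. In particular, it is a $K^{O(k)}$-approximate subgroup.
\item If $S$ is large, then $A^{O(1)}$ is covered by few translates of $SS^{-1}$. In particular, if a large set lies in a left or right coset of $H$, then $A$ is concentrated on $H$.
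\end{enumerate}
\end{fact}

When $A$ is concentrated on $H$, to \defn{pass to} $H$ is to replace $A$ with $A^2\cap H$ and $K$ with $K^{O(1)}$. If the new set is concentrated on a subgroup, then so is the old one. Each proof below makes a bounded number of such passages, and $G$ always denotes the group generated by the current $A$. For example, we may pass to the kernel of a homomorphism which takes few values on $A$.

\begin{fact}[{\cite[Theorem~2.5]{BGT-lin}}]\label{f:BGT}
A $K$-approximate subgroup of $\GL_d(k)$, where $k$ has characteristic $0$, is covered by $K^{O_d(1)}$ cosets of a nilpotent subgroup.
\end{fact}

\section{Approximate subgroups of bounded degree}\label{s:wgp}

The set $\Cr_{\leq D}$ of maps of degree at most $D$ is constructible, and so are composition and inversion when restricted to it. A Zariski-closed subgroup of $\Cr$ of bounded degree is called \emph{algebraic}. It is a linear algebraic group. The closure of any subgroup contained in $\Cr_{\leq D}$ is algebraic, of dimension $O_D(1)$. See \cite[\S2]{BF} for these facts.

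\begin{proposition}\label{p:wgp}
A $K$-approximate subgroup $B\subseteq\Cr_{\leq D}$ is covered by $K^{O_D(1)}$ cosets of an algebraic subgroup of dimension $O_D(1)$.
\end{proposition}
\begin{proof}
It suffices to cover $B$ by $K^{O_D(1)}$ cosets of a subgroup contained in $\Cr_{\leq D^2}$. Suppose that for each $n$ the pair $(B_n,K_n)$ is a counterexample with exponent $n$. Let $B$ and $K$ be the ultraproducts along a non-principal ultrafilter $\U$. Then $B$ is an internal subset of $\Cr_{\leq D}(\K)$, where $\K:=\C^\U$.

Call a nonstandard number \emph{small} if it is at most $K^m$ for some standard $m$. Call a constructible set $Y\subseteq\Cr_{\leq D}(\K)$ \emph{heavy} if $|B|/|B\cap Y|$ is small. Choose an irreducible heavy $Y$ of minimal dimension, and put $Z:=B\cap Y$. No constructible subset of $Y$ of lower dimension is heavy. In other words, $Z$ is in weak general position in $Y$, with $K$ as the scale.

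Let $H$ be the group of all $g\in\Cr(\K)$ with $\dim(gY\mathbin{\triangle}Y)<\dim Y$. It lies in $YY^{-1}\subseteq\Cr_{\leq D^2}(\K)$, and it is constructible because dimension is definable. For $g\notin H$, irreducibility gives $\dim(Y\cap gY)<\dim Y$. The maximum of $|B\cap Y\cap gY|$ over the pseudofinite set $B^2\setminus H$ is attained. Write it as $\eta|B|$. Then $1/\eta$ is not small.

Choose a small integer $M\geq K$ with $|Z|\geq|B|/M$, and put $r:=2M^2$. If $b_1,\dots,b_r\in B$ lie in distinct cosets of $H$, then the sets $b_iZ\subseteq B^2$ meet pairwise in at most $\eta|B|$ points. Hence
\[|B^2|\geq r|Z|-r^2\eta|B|>(2M-1)|B|\geq K|B|,\]
which is impossible. So $B$ is covered by fewer than $r$ cosets of $H$. By \L{}o\'s's theorem, this contradicts the choice of $(B_n,K_n)$ for $\U$-many $n$.
\end{proof}

\begin{lemma}\label{l:normalise}
Let $B$ be a $K^{O(1)}$-approximate subgroup of $\Cr$ which is concentrated on an algebraic subgroup of dimension $O(1)$. Let $S\subseteq\Cr$ be a symmetric set such that $s^{-1}Bs$ is covered by few translates of $B$ for each $s\in S$. Then $B$ is concentrated on an algebraic subgroup $H$ whose identity component $H^\circ$ is nilpotent and normalised by $S$.
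\end{lemma}
\begin{proof}
Let $H$ be the given group. Apply Fact~\ref{f:BGT} to the image of $B^2\cap H$ in the adjoint representation of $H$. Replace $H$ with the preimage of the Zariski closure of the resulting nilpotent group. The kernel of the adjoint representation centralises the identity component, so $H^\circ$ is now nilpotent.

By hypothesis, for any subgroup $H'$ and any $s\in S$,
\begin{equation}\label{e:conj}
B\text{ concentrated on }H'\quad\Longrightarrow\quad B\text{ concentrated on }sH's^{-1}.
\end{equation}
If some $s\in S$ does not normalise $H^\circ$, replace $H$ with $H\cap sHs^{-1}$, which has smaller dimension. This can happen only $O(1)$ times.
\end{proof}

\section{Approximate subgroups of metabelian groups}\label{s:metab}

\subsection{Dimension and sum-product}
\begin{lemma}\label{l:sp}
Let $M$ be an abelian subgroup normalised by $A$, and let $B:=A^k\cap M$ with $2\leq k=O(1)$.
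\begin{enumerate}[(i)]
\item The image of $B$ under a homomorphism from $M$ to a $\Q$-vector space spans a subspace of dimension $K^{O(1)}$.
\item Let $\lambda$ be a homomorphism from $M$ to the additive group of a field of characteristic $0$, not vanishing on $B$. Let $\psi$ be a character of $G$ with $\lambda(gmg^{-1})=\psi(g)\lambda(m)$. Then $\psi$ takes few values on $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Freiman's lemma \cite[Lemma~5.13]{TV}, a finite set $E$ of affine dimension $r$ satisfies $|E+E|\geq(r+1)|E|/2$. This gives (i).

For (ii) we use the argument of Elekes \cite{Elekes}. Put $E:=\lambda(B)$, $P:=\psi(A)$ and $\Sigma:=E+PE$. By Fact~\ref{f:basic}(i), $|\Sigma|\leq L|E|$ with $L=K^{O(1)}$. Each of the $|P||E|$ lines $y=px+e$, with $p\in P$ and $e\in E$, contains $|E|$ points of $E\times\Sigma$. The complex Szemerédi-Trotter theorem \cite{Toth} gives
\[|P||E|^2=O\big((L|P||E|^3)^{2/3}+|P||E|+L|E|^2\big).\]
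So either $|P|=O(L^2)$ or $|E|=O(1)$. In the second case $|P|\leq|\Sigma|=O(L)$, because $E$ has a non-zero element.
\end{proof}

\subsection{General position with respect to normal subgroups}
We write $\ent$ for Shannon entropy. The next lemma adapts the minimisation and fibring arguments of \cite{GMT,GGMT}.

\begin{lemma}\label{l:spread}
There is an absolute constant $c>0$ with the following property. Let $\mathcal N$ be a family of normal subgroups of a group containing $A$. Then $A$ is concentrated on the intersection $G_1$ of a subfamily of $\mathcal N$, and there is a random element $Z$ of $A^2\cap G_1$ with $\Pr(Z\notin N)\geq c$ for every $N\in\mathcal N$ not containing $G_1$.
\end{lemma}
\begin{proof}
We first claim the following, for sufficiently small $\epsilon>0$. If $U$ and $V$ are independent group-valued random variables, each with an atom of mass at least $1-\epsilon$, then
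\begin{equation}\label{e:sparse}
\ent(UV)\geq\tfrac34(\ent(U)+\ent(V)).
\end{equation}
We may assume that both atoms are at $1$. Put $p:=\Pr(U\neq1)$, $q:=\Pr(V\neq1)$ and $s:=p+q$, and let $h$ be the binary entropy function. Then $\ent(U)+\ent(V)=h(p)+h(q)+R$, where
\[R:=p\,\ent(U\mid U\neq1)+q\,\ent(V\mid V\neq1).\]
Let $E$ record which of $U,V$ equal $1$. We have $\ent(UV\mid E)\geq(1-\epsilon)R$. The mutual information of $UV$ and $E$ is at least that of the event $UV\neq1$ and $E$, which is at least $h(s-2pq)-pq\log2$. As $\epsilon\to0$, this quantity is $(1-o(1))s\log(1/s)$, while $h(p)+h(q)\leq2h(s/2)=(1+o(1))s\log(1/s)$. This proves \eqref{e:sparse}.

Now let $X_1,X_2$ be independent and uniform on non-empty subsets $A_1,A_2$ of $A$, chosen to minimise
\[\Phi:=\ent(X_1X_2)-\tfrac23(\ent(X_1)+\ent(X_2)).\]
Comparison with $A_1=A_2=A$ gives $\Phi\leq\log K-\frac13\log|A|$. Since $\ent(X_1X_2)\geq\ent(X_i)$, we also have $\Phi\geq-\frac16(\ent(X_1)+\ent(X_2))$. Hence $|A_i|\geq K^{-6}|A|$.

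Let $\pi$ be the quotient map by some $N\in\mathcal N$. Then
\[\ent(X_1X_2)\geq\ent(\pi X_1\,\pi X_2)+\ent(X_1X_2\mid\pi X_1,\pi X_2).\]
Conditioning on $\pi X_1$ and $\pi X_2$ yields another admissible pair. So minimality gives $\ent(\pi X_1\,\pi X_2)\leq\frac23(\ent(\pi X_1)+\ent(\pi X_2))$. By \eqref{e:sparse}, either $\pi X_1$ and $\pi X_2$ are both constant, or one of them has no atom of mass $1-\epsilon$ or more.

Let $G_1$ be the intersection of the subgroups $N$ of the first kind. Each $A_i$ lies in a coset of $G_1$, so $A$ is concentrated on $G_1$. Take $Z:=X_i^{-1}X_i'$, where $i\in\{1,2\}$ is uniformly random and $X_i'$ is an independent copy of $X_i$. Then $c:=\epsilon/2$ works.
\end{proof}

\begin{fact}[Shearer's inequality \cite{CGFS}]\label{f:shearer}
Let $(W_i)_{i\in I}$ be finitely many random variables. Let $T$ be an independent random subset of $I$ with $\Pr(i\in T)\geq c$ for every $i$. Then $c\,\ent((W_i)_{i\in I})\leq\mathbb E_T\,\ent((W_i)_{i\in T})$.
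\end{fact}

\subsection{Finite abelian quotients}
The point of the following statement is that it is uniform in both the rank of $M$ and the order of $G/M$.

\begin{proposition}\label{p:euclid}
Suppose that $G$ has a torsion-free abelian normal subgroup $M$ with $G/M$ finite abelian. Then $A$ is concentrated on an abelian subgroup.
\end{proposition}
\begin{proof}
The extension splits after $M$ is enlarged to $M\otimes\C$. Diagonalising, we obtain an affine action of $G$ on $\C^I$, with $I$ finite, of the form $(gz)_i=\chi_i(g)z_i+t_i(g)$. Its kernel meets $M$ trivially, so a subgroup is abelian if its image is. We therefore replace $G$ with its image, and $M$ with the group of translations in that image. Whenever $\chi_i$ becomes trivial on $G$, we may discard the $i$th co-ordinate.

\underline{Step I}: Each $b\in A^8\cap M$ has few conjugates under $A$.

Let $\Lambda\leq M$ be the lattice generated by the $G$-conjugates of $b$. The action on $\Lambda$ is commutative. So an element fixing a conjugate of $b$ modulo $3\Lambda$ acts trivially on $\Lambda/3\Lambda$. It acts with finite order, so by Minkowski's lemma it acts trivially on $\Lambda$. Thus distinct conjugates of $b$ are distinct modulo $3\Lambda$.

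It follows that the sums $b'+3b''$, with $b'$ an $A$-conjugate of $b$ and $b''\in A^{10}\cap\Lambda$, are all distinct. They lie in $A^{40}\cap\Lambda$, and Fact~\ref{f:basic}(i) gives the claim.

\underline{Step II}: We may assume that $A^{O(1)}$ has few commutators.

Apply Lemma~\ref{l:spread} to $A^4\cap M$ and the subgroups $\{t_i=0\}$ of $M$. We obtain $I_0\subseteq I$ such that $A^4\cap M$ has few projections to $\C^{I_0}$. We also obtain a random $b\in A^8\cap M$ with $\Pr(t_i(b)\neq0)\geq c$ for each $i\notin I_0$.

Let $a$ be uniform on $A$. For fixed $b$, the conjugate $aba^{-1}$ determines $\chi_i(a)$ whenever $t_i(b)\neq0$. By Step~I and Fact~\ref{f:shearer}, the tuple $(\chi_i(a))_{i\notin I_0}$ has entropy $O(\log K)$. It is therefore constant on a large set. Pass to the common kernel of these characters, and discard their co-ordinates. By Fact~\ref{f:basic}(i), the commutators of $A^{O(1)}$ now take few values.

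\underline{Step III}: We may assume that $G$ has a fixed point.

Apply Lemma~\ref{l:spread} to the subgroups $\ker\chi_i$, pass to $G_1$, and discard the co-ordinates with $\chi_i$ trivial. We now have a random $Z\in A$ with $\Pr(\chi_i(Z)\neq1)\geq c$ for all $i$. When $\chi_i(Z)\neq1$, the element $Z$ has a unique fixed point in the $i$th co-ordinate. Let $z_i$ be the most likely value of this point, and let $p$ be its conditional probability.

Let $Z'$ be an independent copy of $Z$. Let $T$ be the set of $i$ such that $\chi_i(Z)\neq1\neq\chi_i(Z')$ and the two fixed points are either distinct or both equal to $z_i$. Then $\Pr(i\in T)\geq c^2(1-p+p^2)\geq\frac34c^2$.

Fix $Z$ and $Z'$, and let $a$ be uniform on $A$. By Step~II, the pair $(aZa^{-1},aZ'a^{-1})$ takes few values. For $i\in T$, it determines the images under $a$ of the two fixed points, and hence determines $(az)_i$. By Fact~\ref{f:shearer}, $az$ has entropy $O(\log K)$. So $A$ is concentrated on the stabiliser of $z$, which is abelian.
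\end{proof}

\section{The Jonquières group and other special subgroups}\label{s:special}

\subsection{The Jonquières group}
Let $J=\PGL_2(\C(x))\rtimes\PGL_2(\C)$ be the group of maps which permute the lines $x=\text{constant}$, and let $J_0:=\PGL_2(\C(x))$. The \emph{base} of a subgroup of $J$ is its image in $\PGL_2(\C)$.

For $1\neq c\in J_0$, let $R(c)$ consist of $1$ and the elements of $J_0$ with the same fixed points as $c$ on the geometric generic fibre. These are abelian groups, they are permuted by $J$, and any two are equal or meet trivially. In the next two lemmas we assume that $A\subseteq J$, and that the base lies in $Q$, which is either the group $\G_m$ of dilations or the group $\G_a$ of translations of $x$.

\begin{lemma}\label{l:torus}
Suppose that $A$ normalises $R(c)$, where $c$ has two fixed points. Then $A$ is concentrated on a finite-by-nilpotent subgroup $G_1$. If these points are $y=0$ and $y=\infty$ and are fixed by $A$, then we can arrange that $[G_1,G_1]$ consists of maps $(x,y)\mapsto(x,ax^ky)$ with $a\in\C^*$ and $k\in\Z$.
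\end{lemma}
\begin{proof}
The fixed points of $c$ form either an irreducible double cover $\Gamma$ of the $x$-line or a pair of sections. In the second case, pass to the subgroup of index at most $2$ preserving both sections, and let $\Gamma$ be one of them. Then $G$ acts on the normalisation of $\Gamma$ with kernel $M:=G\cap R(c)$. Taking the derivative along the fibres at the points of $\Gamma$ embeds $M$ equivariantly in $\C(\Gamma)^*$.

Suppose that the base is finite, and hence cyclic. Then $G/M$ is a central extension of it by a group of order at most $2$, so $G/M$ is finite abelian. The group $M$ is finitely generated, so its torsion subgroup is finite, and it consists of constants. We conclude by applying Proposition~\ref{p:euclid} to the quotient of $G$ by this torsion subgroup.

Suppose that the base is infinite. It preserves the finite branch locus of $\Gamma$, which must then consist of fixed points of $Q$. So $\Gamma$ is a line with co-ordinate $u$, where $u=x$, or else $u^2=x$ and $Q=\G_m$. The group $G/M$ acts by dilations or translations of $u$. In particular it is abelian, and it acts freely away from its fixed points.

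Suppose that some commutator of $A$ has a zero or pole at a point which is not fixed. On the orbit of that point, its divisor is a non-zero element of the group ring $\Z[G/M]$. Translates of this element by members of $G/M$ which are distinct modulo torsion are linearly independent, as we see by ordering the torsion-free quotient and comparing leading terms. By Lemma~\ref{l:sp}(i), $A$ has few images in $G/M$ modulo torsion. So we can pass to a subgroup with finite base, which is the previous case.

Otherwise $[G,G]\leq\C^*u^\Z$, and $[G,G]\leq\C^*$ if $Q=\G_a$. Then $[[G,G],G]$ consists of constants, which are central. So $G$ is nilpotent.
\end{proof}

\begin{lemma}\label{l:unip}
Suppose that $A$ normalises $R(c)$, where $c$ has one fixed point. Then $A$ is concentrated on a finite-by-nilpotent subgroup.
\end{lemma}
\begin{proof}
After conjugation, each $g\in G$ has the form
\[(x,y)\mapsto(\sigma_g(x),\alpha_g(x)y+\beta_g(x)),\qquad\sigma_g(x)=\lambda_gx+t_g.\]
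Identify $M:=R(c)$ with $(\C(x),+)$. Then $g$ acts on $M$ by $\beta\mapsto(\alpha_g\beta)\circ\sigma_g^{-1}$. Let $\overline G$ be the image of $G$ under the homomorphism which erases $\beta_g$. By the degree of a rational function we mean here the order of its pole at infinity.

\underline{Step I}: We may assume that $\deg\alpha_g=0$ on $G$ and that $\overline G$ is abelian.

Suppose that $A^{20}\cap M$ is trivial and that $A$ has a commutator $c'\neq1$. Then $c'\in J_0\setminus M$. For $a\in A$, the element $[c',a^{-1}c'a]$ lies in $A^{20}\cap M$, so it is trivial. Hence $c'$ and $a^{-1}c'a$ have the same two fixed points. Thus $A$ normalises $R(c')$, and Lemma~\ref{l:torus} applies.

So we may assume that $A^{20}\cap M$ contains some $\beta\neq0$. Functions of distinct degrees are linearly independent. By Lemma~\ref{l:sp}(i), the $A$-conjugates of $\beta$ therefore have few degrees. Pass to the kernel of $g\mapsto\deg\alpha_g$. Then $\chi(g):=\alpha_g(\infty)$ is a character.

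Apply Lemma~\ref{l:torus} to the image of $A$ in $\overline G$, and pass to the preimage of the resulting subgroup. Now $\alpha_g=ax^k$ for each $g\in[G,G]$. Since $\deg\alpha_g=0$ and $\chi(g)=1$, we have $\alpha_g=1$. So $\overline G$ is abelian, and $[G,G]\leq M$. From now on we may assume at each stage that $A^4\cap M$ is non-trivial, since otherwise $G$ is abelian.

\underline{Step II}: The case of a finite base.

Let $k_0\leq\C(x)$ be the fixed field of the base. Then $\overline G$ acts $k_0$-linearly on the finite-dimensional space $M$. An element with $\sigma_g=\mathrm{id}$ commutes with $\overline G$, so it acts as a scalar $\alpha_g\in k_0$. Hence every element has a scalar power, and $\overline G$ is diagonalisable over the algebraic closure of $k_0$. Choose an eigenfunctional not vanishing on $A^4\cap M$, and let $\psi$ be its character. By Lemma~\ref{l:sp}(ii), we may pass to $\ker\psi$. Then $\overline G$ embeds in the base, and Proposition~\ref{p:euclid} applies.

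\underline{Step III}: The case $Q=\G_m$.

Suppose that $B:=A^{20}\cap M$ has an element of degree $j$. Apply Lemma~\ref{l:sp}(ii) to the coefficient of $x^j$ at infinity, on the group of functions of degree at most $j$. We find that $\chi(g)\lambda_g^{-j}$ takes few values on $A$. If two degrees $j\neq j'$ occur in $B$, then $\lambda_g^{j-j'}$ takes few values, and we reduce to Step~II.

If only $j$ occurs, pass to the kernel of $\chi(g)\lambda_g^{-j}$. For $a,a',a''$ in the new $A$, the element $[a,[a',a'']]$ lies in the old $B$ and has degree less than $j$. So it is trivial, and $G$ is nilpotent.

\underline{Step IV}: The case $Q=\G_a$.

The same use of leading coefficients lets us pass to $\ker\chi$. Let $r=K^{O(1)}$ be the dimension of the $\Q$-span of $A^6\cap M$. If $t_g$ takes at most $r$ values on $A$, we reduce to Step~II. Otherwise, each commutator $\beta$ of $A$ satisfies a non-trivial relation
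\begin{equation}\label{e:rel}
\textstyle\sum_ic_i\,g_i\cdot\beta=0,\qquad c_i\in\Q,\quad g_i\in A,\quad\text{the $t_{g_i}$ distinct.}
\end{equation}

Let $G$ act on $\C((1/x))$. Each operator $g-1$ lowers degrees, so $\log g$ is defined. By the Baker-Campbell-Hausdorff formula, $\log g=-t_g\partial_x+a_g$ with $a_g\in x^{-1}\C[[1/x]]$. These operators commute, so $t_ga_h-t_ha_g$ has derivative $0$, and therefore vanishes. Hence there is a single degree-lowering operator $\nabla$ with $g=\exp(t_g\nabla)$ for all $g$.

The power series $\sum_ic_i\exp(t_{g_i}T)$ is non-zero, so it equals $T^m$ times a unit. By \eqref{e:rel}, $\nabla^m\beta=0$. So any product of $m$ operators $g-1$ kills $\beta$. The finitely many commutators of $A$ generate $[G,G]$ as a module, and it follows that $G$ is nilpotent.
\end{proof}

\begin{proposition}\label{p:jonq}
If $A\subseteq J$, then $A$ is concentrated on a finite-by-nilpotent subgroup.
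\end{proposition}
\begin{proof}
A non-trivial nilpotent subgroup of $\PGL_2$ centralises some $c\neq1$. So it has a subgroup of index at most $2$ whose non-trivial elements have the same fixed points as $c$. By Fact~\ref{f:BGT}, we may therefore assume that the base lies in $\G_m$ or $\G_a$. For the same reason, $A^{14}\cap J_0$ is covered by $n=K^{O(1)}$ cosets of some $R=R(c)$.

Suppose that $|A^{12}\cap R|>n$. For each $a\in A$, two elements of $a^{-1}(A^{12}\cap R)a$ lie in the same coset of $R$. So $a^{-1}Ra\cap R\neq1$, and $a$ normalises $R$.

Otherwise $|A^6\cap J_0|\leq n^2$. If $G$ is not abelian, take a commutator $c'\neq1$ of $A$. It has few conjugates under $A$, so we may pass to its centraliser, which normalises $R(c')$. In either case, Lemma~\ref{l:torus} or Lemma~\ref{l:unip} applies.
\end{proof}

\subsection{Normalisers and automorphism groups}
Suppose that the general orbits of a connected algebraic subgroup of $\Cr$ are curves. They are then rational and form a pencil, which the normaliser preserves. By the Noether-Enriques theorem, the normaliser is conjugate into $J$. We write $\F_n$ for the Hirzebruch surfaces.

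\begin{proposition}\label{p:special}
The set $A$ is concentrated on a finite-by-nilpotent subgroup if it is contained in any of the following subgroups of $\Cr$:
\begin{enumerate}[(i)]
\item the normaliser of a non-trivial connected nilpotent algebraic subgroup;
\item an algebraic subgroup of dimension $O(1)$;
\item $\Aut(X)$, where $K_X^2=0$ and $X$ is obtained by blowing up a surface $Y\in\{\PP^2,\F_0,\F_1,\F_2\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $Z$ be the identity component of the centre of the nilpotent group. If its general orbits are curves, Proposition~\ref{p:jonq} applies. Otherwise $Z$ acts simply transitively on a dense orbit. If $Z\cong\G_a\times\G_m$, replace $Z$ with its unipotent part. If $Z\cong\G_a^2$, its normaliser is the affine group of $\C^2$, and Fact~\ref{f:BGT} applies.

There remains the case that $Z=T\cong\G_m^2$, with normaliser $T\rtimes\GL_2(\Z)$. The congruence subgroup of level $3$ is free, and its elements are unipotent or hyperbolic. By Fact~\ref{f:BGT}, we may assume that the image of $G$ is generated by one such element $m$. If $m$ is unipotent, it fixes a monomial, and $G$ is conjugate into $J$.

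Let $m$ be hyperbolic. If all commutators of $A$ are torsion, they lie in a finite normal subgroup $T[n]$, and $G$ is finite-by-abelian. Otherwise some commutator has non-zero image in $T\otimes_\Z\R$, which is the sum of two eigenspaces of $m$. Lemma~\ref{l:sp}(ii), applied to an eigenfunctional, shows that $A$ has few images in $\langle m\rangle$. So $A$ is concentrated on $T$.

(ii) By Lemma~\ref{l:normalise} with $S=\{1\}$, we may assume that the identity component is nilpotent. Then the group is finite, or (i) applies.

(iii) Let $G_0$ be the kernel of the action of $\Aut(X)$ on $\Pic(X)\cong\Z^{10}$. It descends to a closed subgroup of $\Aut(Y)$, so it is algebraic of dimension at most $8$. The quotient $\Aut(X)/G_0$ fixes the isotropic vector $\theta=-K_X$. It acts on the negative definite lattice $\theta^\perp/\Z\theta$ of rank $8$ through a group of order $O(1)$, and the kernel of this action is abelian. This settles the case that $G_0$ is finite.

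If the general orbits of $G_0^\circ$ are curves, Proposition~\ref{p:jonq} applies. Suppose finally that $G_0^\circ$ has a dense orbit. Every curve of negative self-intersection is $G_0^\circ$-invariant, so there are finitely many of them. The subgroup of $\Aut(X)$ preserving each of them has finite index and descends to $Y$. Hence $G_0$ has finite index in $\Aut(X)$, and (ii) applies.
\end{proof}

\section{Reducing the degree}\label{s:degree}

\subsection{Background on the Picard-Manin space}
We refer to \cite{Cantat} for this material. Let $\mathcal Z$ be the direct limit, under pull-back, of the real Néron-Severi groups of the smooth projective models of $\C(x,y)$. The group $\Cr$ acts on $\mathcal Z$. It preserves the intersection form, the integral classes, the nef classes, and the linear form $\kappa$ given on each model $X$ by $\kappa(q):=-K_X\cdot q$. If $\ell$ is the class of a line, then $\deg g=g\ell\cdot\ell$ and $\kappa(\ell)=3$.

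By the Hodge index theorem, $\HH:=\{p:p^2=1,\ p\cdot\ell>0\}$ is a real hyperbolic space, with $\cosh d(p,p')=p\cdot p'$. We will use two elementary inequalities. Let $q,q',v$ lie in the closure of the positive cone, which contains the nef classes, and let $p,p'\in\HH$. Then
\begin{equation}\label{e:cone}
p'\cdot q\leq e^{d(p,p')}\,p\cdot q,\qquad(q\cdot q')\,v^2\leq2(q\cdot v)(q'\cdot v).
\end{equation}
A map $f\in\Cr$ is \emph{loxodromic} if it has positive translation length on $\HH$. This is the case whenever $d(p,f^2p)-d(p,fp)$ exceeds a certain absolute constant. A loxodromic map fixes no non-zero isotropic class.

\begin{fact}\label{f:cremona}\mbox{}
\begin{enumerate}[(i)]
\item {\upshape\cite[Corollary~4.7]{BC}} The centraliser in $\Cr$ of a loxodromic map is virtually cyclic.
\item {\upshape\cite[Theorem~5.3]{Serre}} Every finite subgroup of $\Cr$ has an abelian subgroup of index $O(1)$ which is generated by two elements.
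\end{enumerate}
\end{fact}

\subsection{Maps which almost fix a point}
\begin{lemma}\label{l:NF}
Let $\rho>0$, let $p\in\HH$ be nef, and let $N:=\{g\in\Cr:d(p,gp)\leq\rho\}$. Then, after conjugation, one of the following holds:
\begin{enumerate}[(a)]
\item $N\subseteq\Cr_{\leq D}$ with $D=O_\rho(1)$;
\item $N\subseteq J$;
\item $N\subseteq\Aut(X)$ for a surface $X$ as in Proposition~\ref{p:special}(iii).
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof, implied constants depend on $\rho$. Take a model on which $p$ lives. Let $P$ be the least multiple of $p$ whose sum with the canonical class is pseudo-effective. This sum is not big. Contract $(-1)$-curves of $P$-degree at most $1$, pushing $P$ forward each time, for as long as possible. Call the final surface $Y$, and write $P_Y$ for the image of $P$, which is nef and big.

The class $L:=K_Y+P_Y$ is pseudo-effective but not big, and it is positive on all $(-1)$-curves. A curve of negative $L$-degree would be a $(-1)$-curve. So $L$ is nef and $L^2=0$. Either $L=0$, or $K_Y\cdot L=-P_Y\cdot L<0$. In both cases the face $L^\perp$ of the closed cone of curves contains a $K_Y$-negative extremal ray. This ray is not spanned by a $(-1)$-curve. By the classification of extremal rays \cite[Theorem~1.28]{KM}, either $Y=\PP^2$ and $L=0$, or $Y=\F_n$ and $L=cF$, where $F$ is a fibre class and $c\geq0$. For $\PP^2$ we put $c=0$.

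Let $e_i$ be the total exceptional classes of all points over $Y$, including infinitely near points. Then
\[P=-K_Y+cF-\sum_i\mu_ie_i,\qquad0\leq\mu_i\leq1.\]
For a nef class $q$, put $n_i(q):=q\cdot e_i\geq0$. We have
\begin{equation}\label{e:NF}
P\cdot q=\kappa(q)+c\,F\cdot q+\sum_i(1-\mu_i)n_i(q).
\end{equation}
By \eqref{e:cone}, $P\cdot gq\leq e^{2\rho}P\cdot q$ for all $g\in N^2$. Taking $q=F$ gives $2+c\,F\cdot gF\leq2e^{2\rho}$. If $c\geq2e^{2\rho}$, it follows that $F\cdot gF=0$, so $gF=F$ and (b) holds.

So assume that $c=O(1)$. Since $P_Y$ is nef, $n\leq c+2$, and there are $O(1)$ possibilities for $Y$. Fix a birational map from each of them to $\PP^2$, and conjugate accordingly. Then $P\cdot\ell=O(1)$. By \eqref{e:NF}, for all $g\in N^2$,
\[c\,F\cdot g\ell=O(1),\qquad\sum_i(1-\mu_i)n_i(g\ell)=O(1).\]

Let $I:=\{i:\mu_i>0.99\}$. Since $P$ is nef, a point of $I$ is infinitely near only to points of $I$. Let $X$ be the blow-up of $Y$ along $I$, and put $\theta:=-K_X$. For nef $q$,
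\begin{equation}\label{e:theta}
\theta\cdot q=\kappa(q)+\sum_{i\notin I}n_i(q).
\end{equation}
So $3\leq\theta\cdot g\ell=O(1)$ for $g\in N^2$. Moreover $\theta^2=K_Y^2-|I|$, and $P^2>0$ gives $0.98|I|<K_Y^2+4c$.

Suppose that we find a class $v$ with $v^2\geq1$ and $0<v\cdot g\ell=O(1)$ for all $g\in N$. Then \eqref{e:cone} bounds $g\ell\cdot\ell$, and (a) holds. If $c\geq\frac18$, we can take $v=\theta+mF$ for a suitable $m=O(1)$, since $v^2=\theta^2+4m$. If $c<\frac18$, then $n\leq2$ and $|I|\leq K_Y^2$, so $\theta^2\geq0$. If $\theta^2>0$, take $v=\theta$. If $\theta^2=0$ and $b\theta\neq\theta$ for some $b\in N$, take $v=\theta+b\theta$. Indeed $\theta$ is primitive, so $\theta\cdot b\theta\geq1$, and $b\theta\cdot g\ell=\theta\cdot b^{-1}g\ell=O(1)$.

It remains to consider the case that $\theta^2=0$ and $N$ fixes $\theta$. Let $q$ be ample on $X$, and let $g\in N$. By \eqref{e:theta}, $\sum_{i\notin I}n_i(gq)=\sum_{i\notin I}n_i(q)=0$. So $g^{-1}$ has no base point on $X$. The same holds for $g$, and we obtain (c).
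\end{proof}

\subsection{Approximate groups of isometries}
\begin{lemma}\label{l:comb}
Let $A$ act on $\HH$ by isometries, and let $o\in\HH$. There are a point $p$ on a segment $[o,ao]$ with $a\in A$, a large symmetric set $S\subseteq A^2$ containing $1$, and a function $\tau:S\to\R$ with $\tau(s^{-1})=-\tau(s)$, such that
\begin{equation}\label{e:tau}
d(p,s_1\cdots s_kp)=|\tau(s_1)+\dots+\tau(s_k)|+O(1)\qquad(k\leq6,\ s_i\in S).
\end{equation}
\end{lemma}
\begin{proof}
Write $(x|y)$ for the Gromov product at $o$. Recall that a bounded number of points of $\HH$ can be mapped to a tree with additive error $O(1)$ \cite[Chapitre~2]{GH}. Call a sequence $(x_i)$ a \emph{comb} if there are $t_1\leq t_2\leq\cdots$ with $(x_i|x_j)=t_i+O(1)$ for all $i<j$.

Among any $2^{33}$ points, some $33$ can be ordered to form a comb. To see this in a tree, let $t_1$ be the least product of two of the points. The relation $(x|y)>t_1$ divides them into at least two classes. Choose $x_1$ in a smallest class, discard that class, and repeat. At least half of the points survive each step.

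Hence a proportion of the $33$-tuples from $A$, bounded below by an absolute constant, send $o$ to a comb. By averaging, we can fix $y_0,\dots,y_{16}\in Ao$ such that the set $\mathcal T$ of tuples $(a_1,\dots,a_{16})$ from $A$ for which
\[y_0,\ a_1o,\ y_1,\ a_2o,\ \dots,\ a_{16}o,\ y_{16}\]
is a comb has size $\Omega(|A|^{16})$. Let $S:=\{s:s\mathcal T\cap\mathcal T\neq\emptyset\}\subseteq A^2$. The translates $a\mathcal T$ with $a\in A$ lie in a set of size at most $K^{16}|A|^{16}$. So some tuple belongs to $\Omega(K^{-16}|A|)$ of them, and $S$ is large.

Let $\gamma$ be the unit speed geodesic from $\gamma(0)=o$ through $y_{16}$, and put $u_j:=(y_j|y_{16})$. For a tuple in $\mathcal T$, put $t_j:=(a_jo|y_{16})$. Then
\[u_{j-1}-O(1)\leq t_j\leq u_j+O(1).\]
For $2\leq j\leq15$, the point $\gamma(t_j)$ is within $O(1)$ of the centre of the triangle with vertices $a_1o$, $a_jo$, $a_{16}o$.

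Let $s\in S$ send a tuple of $\mathcal T$ with parameters $t_j'$ to one with parameters $t_j$. Then $s\gamma(t_j')$ is within $O(1)$ of $\gamma(t_j)$ for $2\leq j\leq15$. Comparing distances, we find a number $\tau(s)$ with $t_j-t_j'=\tau(s)+O(1)$ for all these $j$. We can arrange that $\tau(s^{-1})=-\tau(s)$. In particular,
\[|\tau(s)|\leq u_j-u_{j-1}+O(1)\qquad(2\leq j\leq15).\]
By convexity of distance, $d(s\gamma(t),\gamma(t+\tau(s)))=O(1)$ whenever $t$ is within $O(1)$ of $[u_2,u_{14}]$.

Put $p:=\gamma(u_8)$. There are six gaps on either side of $u_8$ in this interval. So adding up to six values of $\tau$ to $u_8$ keeps us within $O(1)$ of the interval, and \eqref{e:tau} follows by induction on $k$.
\end{proof}

\subsection{Main theorem}
\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply Lemma~\ref{l:comb} with $o=\ell$. The point $p$ is nef, being a non-negative combination of $\ell$ and $a\ell$. Let $C_0$ be the implied constant in \eqref{e:tau}, and put
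\[B:=\{b\in S^4:d(p,bp)\leq C_0+1\}.\]
This is a symmetric set containing the commutators of $S$.

\begin{claim}\label{cl:cover}
If every element of a set $Z\subseteq A^{O(1)}$ moves $p$ by $O(1)$, then $Z$ is covered by few translates of $B$.
\end{claim}
\begin{proof}
By Fact~\ref{f:basic}(ii), we may assume that $Z\subseteq xS^2$. Write each $z\in Z$ as $xss'$, and assign to it the number $\tau(s)+\tau(s')$. By \eqref{e:tau} applied to $z_1^{-1}z_2$, any two of these numbers differ by $O(1)$. Divide $Z$ into $O(1)$ parts on which they differ by at most $1$. Each part lies in a translate of $B$.
\end{proof}

So $B$ is a $K^{O(1)}$-approximate subgroup. For $s\in S$, the elements of $s^{-1}Bs$ move $p$ by $O(1)$, by \eqref{e:tau}. Hence $s^{-1}Bs$ is covered by few translates of $B$. Choose $\rho=O(1)$ so that the set $N$ of Lemma~\ref{l:NF} contains all these conjugates. By \eqref{e:tau}, any $s\in S$ with $|\tau(s)|$ sufficiently large is loxodromic. So we may also assume that $N$ contains every element of $S$ which is not loxodromic.

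\underline{Case I}: $S$ contains no loxodromic map.

Then $S\subseteq N$. In cases (b) and (c) of Lemma~\ref{l:NF}, $A$ is concentrated on $J$ or on $\Aut(X)$, and Proposition~\ref{p:jonq} or \ref{p:special}(iii) applies. In case (a), Proposition~\ref{p:wgp} shows that $B$ is concentrated on an algebraic subgroup of dimension $O(1)$. By Claim~\ref{cl:cover} the same holds for $S$, and hence for $A$. We conclude by Proposition~\ref{p:special}(ii).

\underline{Case II}: $S$ contains a loxodromic map $f$.

We first show that $B$ is concentrated on an algebraic subgroup of dimension $O(1)$. In case (a), this is Proposition~\ref{p:wgp}. In cases (b) and (c), $N$ fixes a primitive isotropic class $\theta$, namely the fibre class or $-K_X$. Since $N$ contains $B$ and $f^{-1}Bf$, the group $\langle B\rangle$ fixes both $\theta$ and $f\theta\neq\theta$. Their sum has positive square, so their common stabiliser has bounded degree.

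In case (b), this stabiliser is the closed subgroup preserving two distinct pencils. It maps to $\PGL_2\times\PGL_2$ with finite kernel, so it is algebraic of dimension at most $6$. In case (c), $\langle B\rangle$ acts on $\Pic(X)$ through a finite group. So it lies in a finite extension of the group $G_0$ from the proof of Proposition~\ref{p:special}(iii), which has dimension at most $8$.

Now let $H$ be given by Lemma~\ref{l:normalise}. If $H^\circ\neq1$, then $A$ is concentrated on its normaliser, and Proposition~\ref{p:special}(i) applies. So assume that $H$ is finite. By Fact~\ref{f:cremona}(ii), we may take $H$ to be abelian and generated by two elements.

For $s\in S$, write $f_s:=s^{-1}fs\in fB$. There is a large set $S_1\subseteq S$ such that all $f_s$ with $s\in S_1$ lie in one coset $f'H$, where $f'$ is one of them. Put
\[H_1:=H\cap f'^{-1}Hf',\qquad H_2:=f'H_1f'^{-1}\leq H,\qquad H_0:=H_1\cap H_2.\]
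Since $f'\in S^3$, \eqref{e:conj} shows that $B$ is concentrated on $H_0$.

We claim that $f'$ normalises $H_0$. Write $H_1\cong H_2\cong\Z/n\times\Z/n'$ with $n'\mid n$. Since $H$ has two generators, both $H_1$ and $H_2$ contain its whole $n'$-torsion subgroup $H[n']$, which is therefore normalised by $f'$. The quotients $H_i/H[n']$ are cyclic. So in each of them, $H_0/H[n']$ is the only subgroup of its order. The claim follows.

Since $H$ is abelian, every $f_s$ with $s\in S_1$ normalises $H_0$. There is a large set $S_2\subseteq S_1$ on which the coset $f_sH_0$ is constant. Fix $s_0\in S_2$. As $H_0$ is finite and normalised by $f_{s_0}$, there is $k\geq1$ with $(f_{s_0}h)^k=f_{s_0}^k$ for all $h\in H_0$. Hence $ss_0^{-1}$ centralises $f^k$ for all $s\in S_2$.

So $A$ is concentrated on the centraliser of $f^k$, which is virtually cyclic by Fact~\ref{f:cremona}(i). A virtually cyclic group has a finite-by-cyclic subgroup of index at most $2$. This completes the proof.
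\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ES}]
Suppose that there are at least $N^2/K$ solutions, where $K\geq2$. The Balog-Szemerédi-Gowers theorem in the form of \cite[Theorem~5.4]{Tao} gives a $K^{O(1)}$-approximate subgroup with a translate containing $K^{-O(1)}N$ elements of $A_1$. By Theorem~\ref{t:main}, some coset of a finite-by-nilpotent subgroup contains $K^{-O(1)}N$ elements of $A_1$. Hence $K^{O(1)}\geq N^\eta$.
\end{proof}

\begin{remark}\label{r:sharp}
The finite normal subgroup is necessary. Let $f(x,y)=(x^2y,xy)$, let $p$ be a prime, and let $T[p]$ be the $p$-torsion of the diagonal torus. Then $\{tf^j:t\in T[p],\ |j|\leq p\}$ is a $2$-approximate subgroup. Suppose that it is covered by $C$ cosets of a subgroup $H$, with $p$ large in terms of $C$. Then $H$ contains a non-trivial element of $T[p]$, and an element $tf^j$ with $0<j\leq C$. The latter centralises no non-trivial element of $T[p]$, so $H$ is not nilpotent.

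Nor can the class be bounded independently of $K$. The maps $(x+1,y)$ and $(x,y+x^s)$ generate a torsion-free nilpotent group of class $s+1$. The nilprogressions on these generators are $O_s(1)$-approximate subgroups of arbitrary length (see \cite[\S4]{BDZ}). If a long enough one is covered by a given number of cosets of $H$, then $H$ contains non-trivial powers of both generators.
\end{remark}

We do not claim that the finite normal subgroup in Theorem~\ref{t:main} lies in a bounded power of $A$. Also, while Proposition~\ref{p:wgp} works in any dimension, Sections~\ref{s:special} and \ref{s:degree} are specific to surfaces.

\begin{question}
Does Theorem~\ref{t:main} hold for birational transformations of $\PP^n(\C)$, with an exponent depending only on $n$?
\end{question}

\end{document}
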